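\documentclass[fontsize=11pt,a4paper,DIV=12]{scrartcl}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\defn}[1]{\textsl{#1}}
\DeclareMathOperator{\conv}{conv}

\newtheorem{question}{Question}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\begin{document}

\title{On Flips in Triangulations of Convex Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the triangulations of a convex polytope that use no additional vertices. It has been an open problem whether any two such triangulations of a $3$-dimensional polytope are connected by flips. We show that the answer is no: there is a $3$-polytope with at most $2570$ vertices, no four of them coplanar, whose flip graph is disconnected. Its poset of proper subdivisions can be made disconnected as well.

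Polytopes with a disconnected flip graph were previously known from dimension five on. We show that in every fixed dimension $d\ge 3$ the flip graph of a polytope with $n$ vertices in general position can have $2^{\Omega(n)}$ components.
\end{abstract}

\section{Introduction}

A finite set $P\subset\R^d$ is in \defn{general position} if any $d+1$ of its points are affinely independent, and in \defn{convex position} if each of its points is a vertex of $\conv P$. A \defn{triangulation} of $P$ is a face-to-face decomposition of $\conv P$ into $d$-simplices with vertices in $P$. By a triangulation of a polytope we mean a triangulation of its vertex set.

Let $P$ be in general position. Every set $Z$ of $d+2$ of its points has a unique \defn{Radon partition} into two parts $Z^+$ and $Z^-$ whose convex hulls meet. If a triangulation contains the simplices $Z\setminus z$ for all $z\in Z^+$, we may replace them by the simplices $Z\setminus z$ with $z\in Z^-$. This is a \defn{flip}. The \defn{flip graph} has the triangulations as vertices and the flips as edges. For a $3$-polytope, a flip exchanges two tetrahedra sharing a triangle with three tetrahedra sharing an edge.

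In the plane the flip graph is connected \cite{lawson}. The following is the most restrictive form of the corresponding problem in space, see e.g.\ the introduction of \cite{liu1}.

\begin{question}\label{q:main}
Is the flip graph of every $3$-dimensional polytope connected?
\end{question}

The version that allows interior points is Problem~28 in \cite{mo}. Several results point towards a positive answer. The regular triangulations, i.e., the projections of lower convex hulls, always lie in one component \cite{gkz}. De Loera, Santos and Urrutia \cite{dsu} proved that every triangulation of a $3$-polytope with $n$ vertices admits at least $n-4$ flips, which is false for general point sets. Khoury \cite{khoury} recently proved connectivity for up to eight points in general position. A positive answer to Question~\ref{q:main} was announced in the conference paper \cite{besp}, but \cite{liu1} lists the problem as open, and our result contradicts the announced statement.

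On the negative side, Santos found disconnected flip graphs in dimension six \cite{santos1}, for polytopes of dimension five \cite{santos2}, and for points in general position in dimension six \cite{santos3}. Liu \cite{liu2} found one for a product of two simplices.

The general idea of destroying flips by adding new elements appears in work of Alves Radtke, Keszegh and Lauff \cite{akl}. The flips of a pseudoline arrangement are its triangles. They destroy all triangles of a large red arrangement with few blue lines, by lining the triangles up so that one new line crosses many of them. We do something similar with the flips that threaten a family of tetrahedra. We line them up along a segment, where a single gadget destroys all of them. The gadget creates four flips of its own, and these are lined up in front of other gadgets. In three dimensions this process can be closed into a cycle, so that no threatening flip is left. The main work is to carry this out inside a triangulation without ever using an interior point.

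\subsection{Preliminaries}

We describe triangulations by simplicial chains with integer coefficients. An oriented simplex is written $[p_0,\dots,p_k]$, and the \defn{join} $A*B$ is the bilinear extension of concatenation. For a $k$-chain $A$ we have
$$\partial(A*B)=\partial A*B+(-1)^{k+1}A*\partial B,$$
where the boundary of a vertex is the empty simplex. A tetrahedron is \defn{positive} if $\det[p,q,r,s]:=\det(q-p,r-p,s-p)>0$. A \defn{positive chain} is a sum of positive tetrahedra, and we identify a triangulation with its positive chain. All coordinate systems are affine and positively oriented.

A triangle is a \defn{facet} of a point set if all other points lie strictly on one side of its plane. To \defn{perturb} points means to move them so little that all strict inequalities obtained so far remain true.

\begin{lemma}\label{lem:chain}
Let $P\subset\R^3$ be in general position and let $T$ be a positive chain on $P$. If every triangle of $\partial T$ is a facet, and one of them has coefficient $\pm1$, then $T$ is a triangulation of $P$.
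\end{lemma}

\begin{proof}
The cycle $\partial T$ is, up to sign, the fundamental cycle of the boundary of $\conv P$. The number of tetrahedra containing a generic point is the winding number of $\partial T$ around it, so it is one inside $\conv P$. Every triangle of $T$ that is not a facet cancels in $\partial T$, so it lies in two tetrahedra on opposite sides. These two properties characterize triangulations \cite[Section 4.5]{drs}.
\end{proof}

The second tool is Lawson's flipping argument.

\begin{lemma}[\cite{lawson}]\label{lem:lawson}
Lift a finite planar point set to $\R^3$ so that all points lie on the lower convex hull, and let $M$ be a triangulation using all points. Then the lifted surface of $M$ can be turned into the lower hull by edge flips, each of which attaches a non-degenerate tetrahedron below the surface.
\end{lemma}

\begin{proof}
If the surface is not convex, it is strictly concave at some edge. The two triangles at this edge form a strictly convex quadrilateral, since otherwise an endpoint of the edge would be lifted strictly above the triangle of the other three points. Flipping the edge lowers the surface, so the process ends.
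\end{proof}

\subsection{Our results about $3$-polytopes}

We answer Question~\ref{q:main} in the negative.

\begin{theorem}\label{thm:main}
There is a set of at most $2570$ points in convex and general position in $\R^3$ whose flip graph is disconnected.
\end{theorem}

A \defn{proper subdivision} of a polytope is a face-to-face decomposition into at least two polytopes without new vertices. The proper subdivisions are ordered by refinement. The generalized Baues problem asks whether this poset has the homotopy type of a sphere of dimension $n-d-2$, where $n$ is the number of vertices. This holds in the plane \cite{er} and fails for a point set in dimension six \cite{santos3}.

\begin{cor}\label{cor:baues}
There is a $3$-polytope with at most $2570$ vertices whose flip graph and whose poset of proper subdivisions are both disconnected.
\end{cor}

Such a polytope has at least nine vertices if these are in general position \cite{khoury}, as ours are. So the Baues problem has a negative answer for $3$-polytopes.

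\subsection{Many components and higher dimensions}

Copies of the construction can be combined, and they can be carried to any higher dimension without losing convex or general position.

\begin{theorem}\label{thm:many}
Let $d\ge3$, $m\ge1$ and $n\ge 2570m+2(d-3)$. There is a set of $n$ points in convex and general position in $\R^d$ whose flip graph has at least $2^m$ components.
\end{theorem}

\section{Proofs}

As in \cite{santos2,santos3}, we exhibit a family of simplices that no flip can destroy. We identify simplices with their vertex sets.

\begin{definition}
Let $P\subset\R^d$ be in general position. A family $\F$ of $d$-simplices on $P$ is \defn{locked} if the following holds for every $S\in\F$ and every $e\in P\setminus S$. The part of the Radon partition of $S\cup e$ that contains $e$ also contains two vertices $b,b'$ of $S$ such that $S\cap S'=S\setminus\{b,b'\}$ for some $S'\in\F$.
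\end{definition}

\begin{lemma}\label{lem:lock}
If a triangulation $T$ contains a locked family $\F$, then so does every triangulation in its component of the flip graph.
\end{lemma}

\begin{proof}
Suppose a flip on $Z=S\cup e$ removes $S\in\F$ from $T$. Take $b,b',S'$ as in the definition and put $\rho=S\cap S'$. Then $T$ contains $Z\setminus e$, $Z\setminus b$ and $Z\setminus b'$. Thus the link of $\rho$, which is a path or a cycle, is the $3$-cycle $bb'e$. But $S'\setminus\rho$ is an edge of this link that avoids both $b$ and $b'$, a contradiction.
\end{proof}

Our locked tetrahedra will be almost flat convex quadrilaterals, each diagonal of which is an edge of another one. We build them in three steps. First we construct a small triangulated polytope with some marked edges. Then we put nine points near each marked edge, so that one of them has a prescribed graph in its link. Finally we split each of these special points into a cluster.

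\begin{definition}
A \defn{scaffold} consists of a set $P_0\subset\R^3$ in convex and general position, a triangulation $T_0$ of it, and a non-empty set of pairwise disjoint edges of $\conv P_0$, the \defn{rods}. Whenever two rods span a tetrahedron of $T_0$, one of them is declared a \defn{guard} of the other, and the other is its \defn{ward}. We require that the link of each rod, which is a path, contains exactly eight rods, in the order
$$\text{guard, guard, ward, ward, ward, ward, guard, guard},$$
and that some facet contains no rod.
\end{definition}

The next construction places a twisted prism, as in Sch\"onhardt's polyhedron \cite{schoenhardt}, on every face of an octahedron.

\begin{lemma}\label{lem:scaffold}
There is a scaffold with $74$ points and $24$ rods.
\end{lemma}

\begin{proof}
Indices are taken modulo $3$. Let $A_1,A_2,A_3$ be ten times the unit vectors, and let
$$B_1=(9,3,0),\qquad B_2=(0,9,3),\qquad B_3=(3,0,9).$$
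Reflecting in the coordinate planes gives $18$ points. They satisfy $x+y+z\le12$ and $7x+9y+3z\le 90$, with equality exactly on $B_1B_2B_3$ and on $B_1A_2B_2$, respectively. By symmetry we get $8+24=32$ facets, and $18$ points cannot have more. Add $C=(c,c,c)$ and its seven reflections, with $c$ slightly larger than $4$. This replaces the facet $B_1B_2B_3$ by the three facets $B_iB_{i+1}C$, and likewise in the other octants.

In the positive octant take the ten tetrahedra
$$[A_i,B_i,A_{i+1},B_{i+1}],\quad [A_i,B_i,B_{i+1},C],\quad [A_i,B_i,C,A_{i-1}],\quad [A_1,A_2,A_3,C].$$
At $c=4$ their determinants are $60$, $42$, $20$ and $200$, so they are positive. The boundary of their sum is
$$\sum_i\bigl([B_i,A_{i+1},B_{i+1}]+[B_i,B_{i+1},C]-[A_i,B_i,A_{i+1}]\bigr)-[A_1,A_2,A_3].$$
Add all reflected tetrahedra, oriented positively, and a triangulation of the octahedron $\conv\{\pm A_i\}$. The triangles $A_iB_iA_{i+1}$ lie in coordinate planes and cancel against their mirror images. The faces of the octahedron cancel too. After a perturbation, Lemma~\ref{lem:chain} gives a triangulation of the $26$ points.

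Call the four images of the hull edge $A_iB_i$ the edges of type $i$. The link of $A_1B_1$ is the path
$$B_3,\ A_3,\ C,\ B_2,\ A_2,\ B_2',\ C',\ A_3',\ B_3',$$
where a prime denotes reflection in the plane $z=0$. By symmetry, the link of any edge of type $i$ contains four typed edges, of types $i-1,i+1,i+1,i-1$ in this order.

We can subdivide a hull edge, together with all simplices containing it, and push the new vertex slightly beyond the two facets at that edge. The result is again a triangulated simplicial polytope. In this way cut each of the twelve typed edges into five pieces, and perturb. Let the second and fourth pieces be the rods. If a rod of type $i$ and a rod of type $i+1$ span a tetrahedron, let the former be the guard. This gives the required order in every link, and the facet $B_1B_2C$ is disjoint from all rods.
\end{proof}

Next we describe the graphs that we want to see in the links. From now on the index $i$ is taken modulo $4$.

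\begin{definition}
A \defn{web} is a plane straight-line graph that consists of a \defn{body} and four \defn{legs}. The body is a triangulation of a convex quadrilateral $a_1a_2a_3a_4$, with all its other vertices in the interior. The legs are edges $a_id_i$ outside the body, with direction vectors $\ell_i$ pointing to $d_i$. We require the following.
\begin{itemize}
\item[(W1)] The legs, prolonged to rays, cut the outside of the body into four unbounded faces. These and the triangles of the body are exactly the domains of linearity of a convex piecewise affine function $\varphi$.
\item[(W2)] The lines of the four legs are neither concurrent nor all parallel.
\item[(W3)] The quadrilateral $d_1d_2d_3d_4$ is convex, counterclockwise, and contains the body in its interior. Moreover $\det(\ell_i,\ell_{i+1})>0$, and $d_i-d_{i-1}$ is a combination of $\ell_i$ and $\ell_{i+1}$ with positive coefficients.
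\end{itemize}
\end{definition}

For a directed edge $aa'$ of a web we write $R$ and $L$ for the faces on its right and left. We write $F_i$ for the unbounded face between the legs $i-1$ and $i$. So the leg $a_id_i$ has $R=F_i$ and $L=F_{i+1}$. Let $J$ be the counterclockwise rotation by a right angle.

\begin{lemma}\label{lem:web}
Every sufficiently small perturbation of a web is a web. Moreover, for every web the linear map that sends a family $(c_F)$ of vectors in $\R^2$, one for each face, to the numbers $\det(a'-a,\,c_L-c_R)$, one for each edge $aa'$, is surjective.
\end{lemma}

\begin{proof}
Let the body have $k$ interior vertices. Consider the continuous functions that are affine on every face. Let $\lambda_i\neq0$ be an affine function vanishing on the leg $i$. The pieces on $F_{i+1}$ and $F_i$ differ by a multiple $\omega_i\lambda_i$, where $\sum\omega_i\lambda_i=0$. By (W2) the $\lambda_i$ span all affine functions. So the solutions $\omega$ form a line, which depends continuously on the legs. A function is determined by a free choice of its piece on $F_1$, of $\omega$, and of its values at the interior vertices.

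Consequently a slightly perturbed web carries a function whose pieces are close to those of $\varphi$. It is still strictly convex across every edge. The remaining conditions are open, which proves the first claim.

We also see that these functions form a space of dimension $k+4$. A family $(c_F)$ is in the kernel of our map if and only if the vectors $Jc_F$ have matching tangential components along all edges, i.e., if they are the gradient of such a function. So the kernel has dimension $k+3$. There are $2k+6$ faces and $3k+9$ edges, and $2(2k+6)-(k+3)=3k+9$.
\end{proof}

A \defn{chart} at a vertex $o$ of a polytope is a coordinate system with origin $o$ in which every other vertex $v=(x_v,y_v,z_v)$ has $z_v>0$. We put $\bar v=(x_v/z_v,\,y_v/z_v)$. This projects the link of $o$ in any triangulation onto a plane triangulation of a convex polygon.

\begin{lemma}\label{lem:hubs}
Given a scaffold, we can add nine points arbitrarily close to the interior of each rod and perturb, so that the resulting set $P_1$ is in convex and general position and has a triangulation $T_1$ with the following properties. All tetrahedra and facets that contain no rod survive. One of the nine points of each rod is its \defn{hub}, and hubs inherit the names guard and ward from their rods. Every hub $o$ has a chart in which:
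\begin{itemize}
\item[(H1)] The projected link of $o$ contains a web $G_o$. The corners and leg ends of $G_o$ are the other eight new points of the rod. The quadrilateral of the leg ends contains the projections of all other points in its interior.
\item[(H2)] The hubs among the vertices of $G_o$ are exactly the wards of $o$. Each face $F_i$ contains the projection of exactly one guard $o'$ of $o$ in its interior, and $od_i$ is an edge of $G_{o'}$.
\item[(H3)] The interior vertices of the body are new points of the wards, or vertices of the link of the rod that lie on or between its wards.
\end{itemize}
Finally, no tetrahedron of $T_1$ contains three hubs, and two hubs in a common tetrahedron are guard and ward.
\end{lemma}

\begin{proof}
\emph{A planar picture for each rod.} Fix a rod $t$. Choose coordinates $(s,y,z)$ such that $t$ lies on the $s$-axis, centered at the origin, and all other points of $P_0$ have $y,z>0$. Call $\theta=y/z$ the \defn{slope} of a point. It is strictly monotone along the link of $t$. The two ends of the link have the extreme slopes. All other points of $P_0\setminus t$, and all interior points of other rods, have slopes strictly in between. In an auxiliary $(x,y)$-plane we draw a point of slope $\theta$ at $(0,\theta)$, and we call the line $x=0$ the \defn{axis}.

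Choose $0<\tau_1<\tau_2<\tau_3<\tau_4$, different from the slopes of the link vertices, as follows. The number $\tau_1$ separates the two low guards and $\tau_4$ separates the two high guards. The number $\tau_2$ is just below all wards and $\tau_3$ is just above them. Let $\varphi_0=\max(0,\alpha_+,\alpha_-,\beta_+,\beta_-)$, where
\begin{align*}
\alpha_+&=x+y-\tau_3, & \beta_+&=-x+2y-\tau_3-\tau_4,\\
\alpha_-&=-x-y+\tau_2, & \beta_-&=x-2y+\tau_1+\tau_2 .
\end{align*}
The sums $\alpha_++\alpha_-$ and $\beta_++\beta_-$ are distinct negative constants. Hence $\varphi_0$ vanishes exactly on a parallelogram $a_1a_2a_3a_4$, and its other four domains $F_i$ are separated by rays from the corners that satisfy (W2). These rays have the directions
$$\ell_1=(1,0),\quad\ell_2=(1,2),\quad\ell_3=-\ell_1,\quad\ell_4=-\ell_2 .$$
The numbers $\tau_j$ cut the axis into five intervals, on which the maximum is attained by $\beta_-,\alpha_-,0,\alpha_+,\beta_+$ in this order. So the wards lie inside the parallelogram, and each $F_i$ contains exactly one guard in its interior. There are two corners on each side of the axis and no side is vertical, so the corners have distinct non-zero $x$-coordinates.

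Put $d_i=a_i+r\ell_i$ with $r$ large. Then (W3) holds, since $\ell_i-\ell_{i-1}=\ell_i+\ell_{i+1}$. The quadrilateral $d_1d_2d_3d_4$ contains the origin and the drawing of the link in its interior. The \defn{guard triangle} in $F_i$ is spanned by $d_i$ and the guard in $F_i$, and we say that $d_i$ is \defn{assigned} to this guard. Finally put $e^\pm=(\pm x_0,0)$. We take $x_0>0$ so small that these points lie inside an unbounded face, outside the guard triangles, and closer to the axis than all $a_i$ and $d_i$.

\smallskip
\emph{The new points.} Lift each point $(x,y)$ to the height $w=x^2$. The ten points $a_i,d_i,e^\pm$ have distinct non-zero $x$-coordinates. So they are vertices of the lower hull of the lifted picture, and the drawing of the link is an edge of it. The two faces at this edge are spanned by it and by $e^+$ and $e^-$, respectively. Perturb the heights of the $a_i$ and $d_i$ so that all other faces are triangles. We now use the vectors
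$$\nu(p)=(x,y,1,w)\quad\text{for }p=(x,y),\qquad \nu(o)=(0,0,0,1).$$
We call them the \defn{model} of $t$. It is the lifted picture together with a point $o$ at vertical infinity.

Scale the coordinate $s$ so that $t$ has the ends $(\pm1/x_0,0,0)$. For a small $\eps>0$, the same for all rods, place the ten points $p$ and the hub $o$ in space at
$$\Bigl(\frac xw,\ \eps\,\frac yw,\ \eps\Bigl(\frac1w-\frac1{x_0^2}\Bigr)\Bigr)\qquad\text{and}\qquad\Bigl(0,\ 0,\ -\frac{\eps}{x_0^2}\Bigr).$$
Then $e^\pm$ are the ends of $t$. The other nine points are new, and they tend to distinct interior points of $t$ as $\eps\to0$.

The coordinates $(s,\ y/\eps,\ z/\eps+1/x_0^2)$ form a chart at $o$. Append a fourth coordinate $1$ and rescale each vector by a positive factor. The eleven points of $t$ then become the vectors $\nu(p)$ and $\nu(o)$. Every other point of $P_1$ tends to $\nu(0,\theta)$, where $\theta$ is the slope of its limit position. We conclude:
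\begin{equation}\label{eq:model}
\text{every non-zero orientation in the model is the true orientation for small $\eps$.}
\end{equation}
For the same reason the new points, being vertices in the model, are vertices of $\conv P_1$. The old points clearly stay vertices.

\smallskip
\emph{A chain for each rod.} Let the \defn{axis points} of $t$ be the vertices of its link and, for each ward, the hub of this ward and its leg end assigned to $t$. The last two are drawn at their limit slopes.

We triangulate the parallelogram, using all axis points inside it. Take a lower hull where the corners have height $0$ and the axis points $(0,\theta)$ have heights $\theta^2-h$, generically perturbed, with $h$ large. Then consecutive axis points in the parallelogram are adjacent. Extend this triangulation, the legs and the guard triangles to a triangulation $M$ of $d_1d_2d_3d_4$ that uses all axis points and all ten other points.

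Let $K_t$ be the sum of the cones from $o$ over the triangles of $M$ and of the tetrahedra that Lemma~\ref{lem:lawson} attaches for the heights $w$, all oriented positively in the model. If one of these tetrahedra contains two axis points, they are consecutive, and we call their segment an \defn{axis edge}. Orient $t$ and its link path $\Lambda_t$ so that $t*\Lambda_t$ is positive, and let $\Lambda'_t$ be $\Lambda_t$ subdivided at the axis points. The boundary of $K_t$ consists of the lower hull and the four triangles $od_{i-1}d_i$, so
$$\partial K_t=\partial t*\Lambda'_t+H_t .$$
Here the plane of each triangle of $H_t$ supports the model and meets it only in the three vertices. Its only possible point on the axis segment is an end of the link. By \eqref{eq:model}, the triangles of $H_t$ are facets of $P_1$.

Consider the link of an axis edge in $K_t$. It is a $1$-chain with boundary $\pm(e^+-e^-)$. By positivity, all its edges are strictly monotone in the coordinate $s$, in the same direction. So it is a single monotone path between the ends of $t$. If the axis edge is a guard, then the guard triangle shows that this path contains the edge from $o$ to the assigned leg end.

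\smallskip
\emph{Gluing the chains.} Let $t'$ be a ward of $t$, oriented as in $\Lambda_t$. The tetrahedra of $K_{t'}$ that contain $t$ add up to $t*\Pi_{t,t'}$, where $\Pi_{t,t'}$ is a monotone path along $t'$. The two extra axis points that $t'$ contributes to the picture of $t$ are consecutive on this path. In $K_t$, replace every axis edge lying in a ward $t'$ by the subpath of $\Pi_{t,t'}$ with the same ends. In the model this only subdivides axis edges. So the resulting chain $\tilde K_t$ is positive by \eqref{eq:model}, and
$$\partial\tilde K_t=\partial t*\Bigl(\Lambda_t+\sum_{t'}(\Pi_{t,t'}-t')\Bigr)+H_t ,$$
where $t'$ runs over the wards of $t$. Define
$$T_1=T_0+\sum_t\bigl(\tilde K_t-t*\Lambda_t\bigr)-\sum_t\sum_{t'}t*(\Pi_{t,t'}-t').$$
A tetrahedron of $T_0$ with one rod is subtracted once. One with two rods is subtracted twice and added back once. The term $-t*\Pi_{t,t'}$ cancels against a part of $\tilde K_{t'}$. So $T_1$ is positive. As $\Pi_{t,t'}-t'$ is a cycle, we have
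$$\partial T_1=\partial T_0+\sum_t(H_t-t*\partial\Lambda_t).$$
The chain $t*\partial\Lambda_t$ consists of the two old facets at $t$, and the old facets without a rod remain facets for small $\eps$. After a perturbation to general position, $T_1$ is a triangulation by Lemma~\ref{lem:chain}.

\smallskip
\emph{The webs.} Let $G_o$ consist of the legs and the triangulation of the parallelogram, subdivided as in $\tilde K_t$. Its edges lie in triangles that contain no guard, so they are in the link of $o$ in $T_1$. Consider $G_o$ in the planar picture. Its body is induced by a convex function $\psi$ that vanishes on the boundary of the parallelogram: this was so before the subdivision, and we can lower each subdividing point slightly. Extend $\psi$ by zero. Then $\varphi_0+\eta\psi$ shows (W1) for small $\eta>0$. For small $\eps$ the true projection of $G_o$ is close to the planar picture, so it is a web by Lemma~\ref{lem:web}.

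Now (H1)--(H3) hold by construction. In particular, the hub of a ward and its assigned leg end span an axis edge of the body, and this edge was not subdivided. A tetrahedron of $\tilde K_t$ contains new points only of $t$ and of at most one ward, which gives the last claim.
\end{proof}

In the last step we replace each hub by a small copy of the reciprocal figure of its web, in the sense of Maxwell \cite{maxwell}. We draw this figure with its edges parallel to those of the web. Each edge of the web then spans a flat quadrilateral with its dual edge.

\begin{lemma}\label{lem:split}
In the situation of Lemma~\ref{lem:hubs}, we can replace every hub $o$ by a cluster of points arbitrarily close to it, one for each face of $G_o$, and perturb, so that the following holds. The resulting set $P_2$ is in convex and general position. It has a triangulation $T_2$, and all tetrahedra and facets without a hub survive. For each edge of each web, $T_2$ contains a tetrahedron, called a \defn{sliver}, whose vertices are arbitrarily close to the hub and to the ends of the edge. If a set of hubs contains the guards of all its members, then the slivers of these hubs form a locked family.
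\end{lemma}

\begin{proof}
\emph{The reciprocal figures.} Fix a hub $o$ and its chart. Let $\varphi_F(p)=\langle Jc_F,p\rangle-\gamma_F$ be the piece of $\varphi$ on the face $F$ of $G_o$. Strict convexity across a directed edge $aa'$ means that
\begin{equation}\label{eq:recip}
c_L-c_R=\omega\,(\bar a'-\bar a)\quad\text{for some }\omega>0.
\end{equation}
The lower hull of the points $(c_F,\gamma_F)$ is dual to the web. All these points are vertices of it, and it has one face for each vertex $a$ of the body. This face projects to the convex polygon $N_a$ whose counterclockwise edges are the segments $c_Rc_L$ for the edges leaving $a$. The polygons $N_a$ tile the convex quadrilateral $c_1c_2c_3c_4$, where $c_i=c_{F_i}$. All other points $c_F$ lie in its interior.

We need two genericity conditions.
\begin{itemize}
\item[(G1)] If $aa'$ is an edge of $G_o$ and $F\ne R,L$, then $(c_F-c_R,0)$ is not parallel to the plane $oaa'$.
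\item[(G2)] If a guard $o'$ projects into the face $F$, if $F'\ne F$, and if $v\in P_1\setminus\{o,o'\}$, then $(c_{F'}-c_F,0)$ is not parallel to the plane $oo'v$.
\end{itemize}
Let $\Phi_F$ be the linear function on $\R^3$ with $\Phi_F(p,1)=\varphi_F(p)$. In (G1) the planes $\ker(\Phi_F-\Phi_R)$ and $oaa'$ are different, since $\varphi_F<\varphi_R$ inside the edge. In (G2) the planes $\ker(\Phi_{F'}-\Phi_F)$ and $oo'v$ are different, since $\varphi_{F'}<\varphi_F$ at the projection of $o'$. Each such pair of planes meets in a line. Tilt the chart slightly so that the plane $z=0$ contains none of these finitely many lines. The restrictions of the same $\Phi_F$ to the new plane $z=1$ still give (W1), and the other properties of the chart are open. We compute $c_F$ and $\gamma_F$ in the new chart. The non-zero vector $(c_{F'}-c_F,0)$ lies in the plane $z=0$ and in $\ker(\Phi_{F'}-\Phi_F)$, so (G1) and (G2) now hold.

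\smallskip
\emph{The clusters.} Replace $o$ by the points
$$q_F=(\eps u_F,\ \eps^2\gamma_F),$$
where $\eps$ is a new small parameter, common to all hubs, and $u_F\in\R^2$ is a variable close to $c_F$. We write $q_i=q_{F_i}$. Let $\pi_o$ be the map that replaces each ward $o'$ of $o$ by that point of the cluster of $o'$ whose face contains the projection of $o$. It fixes all other points. The \defn{sliver} of the edge $aa'$ of $G_o$ is
$$[q_R,q_L,\pi_o(a),\pi_o(a')].$$
It does not depend on the direction of the edge.

Suppose two points $v,v'$ of the new set tend to points of $P_1\setminus o$ as $\eps\to0$. Writing $\bar v$ and $z_v$ for the data of the limits, we have in the chart of $o$
\begin{align}
\det[q_F,q_{F'},v,v']&=\eps\,\bigl(z_vz_{v'}\det(\bar v'-\bar v,\ u_{F'}-u_F)+O(\eps)\bigr),\label{eq:two}\\
\det[q_F,q_{F'},q_{F''},v]&=\eps^2\bigl(z_v\det(u_{F'}-u_F,\ u_{F''}-u_F)+O(\eps)\bigr).\label{eq:three}
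\end{align}
Divide the determinant of each sliver by $\eps$. This gives a polynomial map in $\eps$ and the variables $u$ of all hubs. At $\eps=0$ it is linear in $u$ and splits into one block for each hub, by \eqref{eq:two}. It vanishes at $u=c$ by \eqref{eq:recip}, and it is surjective by Lemma~\ref{lem:web}. The implicit function theorem gives a continuous function $u(\eps,\delta)$ near $(0,0)$, with $u(0,0)=c$, for which every sliver has determinant $\eps\delta$.

Take $\delta=0$ and $\eps>0$ small. Then all slivers are planar. We omit $\pi_o$ from the notation when discussing a single sliver. By \eqref{eq:recip},
$$q_L-q_R=\lambda'(a'-q_R)-\lambda(a-q_R)$$
with small positive numbers $\lambda,\lambda'$. So the sliver is a strictly convex quadrilateral with the diagonals $aq_L$ and $a'q_R$.

No fifth point lies in its plane. For a point of the cluster of $o$ this follows from (G1). For a point in the same cluster as $a$ or $a'$ it follows from (G2), applied at that ward. For all other points it follows from the general position of $P_1$.

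We fix $\eps$ so small that this and all orientation claims below hold. Then we take $\delta>0$ much smaller, and finally we perturb the points to general position. This is the set $P_2$. All slivers are now positive.

\smallskip
\emph{The slivers are locked.} Let $S$ be a sliver and $e\in P_2\setminus S$. At $\delta=0$ the set $S\cup e$ spans $\R^3$, so its affine dependence is unique up to scale and varies continuously. At $\delta=0$ this dependence is positive on one diagonal and negative on the other. Hence in $P_2$ the Radon partition of $S\cup e$ has one diagonal on one side, and the other diagonal together with $e$ on the other side. It remains to write each diagonal as $S\cap S'$ for a sliver $S'$ of the same hub or of a guard.

If $a$ is a vertex of the body, the diagonal $aq_L$ lies in the sliver of the next edge counterclockwise around $a$. As $a$ has degree at least three, the two slivers share no further vertex. The only remaining diagonals are the segments $d_iq_i$ in the slivers of the legs. Let $o'$ be the guard that projects into $F_i$. By (H2) the segment $od_i$ is an edge of $G_{o'}$, and $\pi_{o'}(o)=q_i$. The sliver of this edge consists of $q_i$, $d_i$ and two points of the cluster of $o'$, as required.

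\smallskip
\emph{A chain for each hub.} After rescaling, the cluster of $o$ is a small perturbation of the points $(c_F,\gamma_F)$. So its lower hull consists of a triangulation of each polygon $N_a$. Let $Q_a$ be this triangulation, as a counterclockwise $2$-chain on the points $q_F$. Write the star of $o$ in $T_1$ as $o*M_o$, and let $M_F$ be the part of $M_o$ that projects into the face $F$. Put
$$K_o=\sum_F q_F*M_F+\sum_{aa'}[q_R,q_L,a,a']+\sum_a Q_a*a+\sum_i[q_i,q_{i+1},d_i,d_{i-1}].$$
The second sum runs over the edges of $G_o$ and the third over the vertices of the body.

All tetrahedra of $\pi_oK_o$ are positive. Those of the first sum are close to tetrahedra of $T_1$, and those of the second are the slivers. For the third sum use \eqref{eq:three}. For the fourth use \eqref{eq:two}, \eqref{eq:recip} and the inequality $\det(\bar d_{i-1}-\bar d_i,\ell_i)>0$, which follows from (W3).

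To compute $\partial K_o$ we use
\begin{align*}
\partial(q_F*M_F)&=M_F-q_F*\partial M_F,\\
\partial[q_R,q_L,a,a']&=(q_L-q_R)*[a,a']+[q_R,q_L]*(a'-a),\\
\partial(Q_a*a)&=\partial Q_a*a-Q_a .
\end{align*}
The chain $\partial M_F$ consists of the directed edges of the web that have $F$ on their left, and of $[d_{i-1},d_i]$ if $F=F_i$. Thus all triangles containing an edge of the web cancel. So do the triangles $[q_R,q_L,a]$ with $a$ in the body. Adding the boundary of the fourth sum, we get $\partial K_o=M_o+H_o$ with
$$H_o=-\sum_aQ_a+\sum_i\bigl([q_i,q_{i+1},d_{i-1}]+[q_{i+1},d_i,d_{i-1}]\bigr).$$

The triangles of $Q_a$ lie on the lower hull of the cluster, and all other points are above them by \eqref{eq:three}. So they are facets of $P_2$. In particular all cluster points are vertices, and $P_2$ is in convex position.

The other eight triangles of $H_o$ are facets as well. Indeed, by (W3) the edge directions of the two convex quadrilaterals $c_1c_2c_3c_4$ and $\bar d_1\bar d_2\bar d_3\bar d_4$ alternate around the circle, in the order $\ell_i,\ \bar d_i-\bar d_{i-1},\ \ell_{i+1}$. So the outer normal of $c_ic_{i+1}$ is maximized over all projected points only at $\bar d_{i-1}$. Similarly, the outer normal of $\bar d_{i-1}\bar d_i$ is maximized over the $c_F$ only at $c_{i+1}$. Now \eqref{eq:two}, \eqref{eq:three} and (H1) show that all other points lie strictly on one side of each of the eight triangles.

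\smallskip
\emph{Gluing the chains.} Let $o'$ be a ward of $o$. Then $oo'$ is an interior edge of $T_1$. Its star is $[o,o']*Z_{o,o'}$, where the cycle $Z_{o,o'}$ contains no hub. Define
$$T_2=T_1+\sum_o\bigl(\pi_oK_o-o*M_o\bigr)-\sum_o\sum_{o'}o*\bigl(\pi_o(o')-o'\bigr)*Z_{o,o'} ,$$
where $o'$ runs over the wards of $o$. As before, the tetrahedra of $T_1$ with one or two hubs cancel. The hub $o$ projects into the interior of a face of $G_{o'}$. So the part of $\pi_{o'}K_{o'}$ that contains $o$ is exactly $[o,\pi_o(o')]*Z_{o,o'}$, and it cancels too. Hence $T_2$ is a positive chain on $P_2$ that contains all slivers.

The chain $\sum_{o'}(\pi_o(o')-o')*Z_{o,o'}$ is a cycle, and it equals $\pi_oM_o-M_o$. Therefore
$$\partial T_2=\partial T_1+\sum_o(H_o+o*\partial M_o).$$
The term $o*\partial M_o$ removes the four old facets at $o$, and the old facets without a hub remain facets. By Lemma~\ref{lem:chain}, $T_2$ is a triangulation.
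\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemmas~\ref{lem:hubs} and~\ref{lem:split} to the scaffold of Lemma~\ref{lem:scaffold}. The set $P_1$ has $74+24\cdot9=290$ points. By (H3), the body of a web has at most $45$ interior vertices: eleven for each ward, and one of the points $\pm A_i$. So a web has at most $96$ faces, and $|P_2|\le290+24\cdot95=2570$.

The triangulation $T_2$ contains the locked family of all slivers. By (H1) and (H3) the vertex $C$ lies in no sliver. Coning from $C$ over all facets that avoid it gives a triangulation without slivers. By Lemma~\ref{lem:lock} the two triangulations lie in different components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:baues}]
This reduction is standard, compare \cite{santos3}. Take an inclusion-minimal spanning subset $P$ of $P_2$ whose flip graph is disconnected. The cells of a proper subdivision of $\conv P$ are simplicial polytopes with fewer vertices. So they can be triangulated and flipped independently, and their flip graphs are connected. Hence all triangulations refining a given proper subdivision lie in one component of the flip graph of $P$. Comparable subdivisions determine the same component, and every component occurs. Thus the poset is disconnected.
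\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
We begin with $d=3$. Two simplicial polytopes can be glued along a facet, after a projective transformation of one of them, so that the union is convex and all other facets survive \cite[Section 3.2]{rg}. Glue $m$ copies of our scaffold in a row, using the facet $B_1B_2C$ and the opposite one, and perturb. These facets are disjoint from the rods, so the result is a scaffold.

Lemmas~\ref{lem:hubs} and~\ref{lem:split} give a set $P$ of at most $2570m$ points and a triangulation containing locked families $\F_1,\dots,\F_m$, one for each copy. The tetrahedra at a gluing triangle and the facets at its edges contain no rod, so they survive. Hence the gluing triangles still cut $\conv P$ into $m$ triangulated convex pieces, and the $j$-th piece contains $\F_j$. For $I\subseteq\{1,\dots,m\}$, keep the triangulation in the pieces with $j\in I$, and use the cone from $C$ in the others. The resulting triangulation $T_I$ contains $\F_j$ if and only if $j\in I$. By Lemma~\ref{lem:lock} the $2^m$ triangulations $T_I$ lie in different components.

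Fix a vertex $q$ that lies in no member of any $\F_j$. If $S$ is such a member and $p$ is close enough to $q$, then $S\cup p$ and $S\cup q$ have corresponding Radon partitions. To increase the number of points by one, add such a point $p$ in a plane that touches $\conv P$ only at $q$, and perturb. The set stays in convex position and the families stay locked. Extend each $T_I$ by coning from $p$ over the facets it sees.

To increase the dimension by one, take such a point $p$ in the interior of $\conv P$. Form the bipyramid over $\conv P\times\{0\}$ with the apexes $v=(p,1)$ and $v'=(p,-1)$. It is a simplicial polytope, triangulated by the cones from $v$ and $v'$ over $T_I$. This remains true after a perturbation to general position.

We claim that $\{S\cup v:S\in\F_j\}$ is locked. Before the perturbation, the affine dependence of $S\cup v\cup e$ for $e\in P\setminus S$ is that of $S\cup e$. For $e=v'$ it is obtained from that of $S\cup p$ by substituting $p=(v+v')/2$. The coefficients of $e$ and of the vertices of $S$ are non-zero, so their signs survive the perturbation. Thus the same vertices $b,b'$ work, with $S'\cup v$ in place of $S'$. The new family lies in the triangulation obtained from $T_I$ if and only if $j\in I$, and it still avoids $q$. So we can repeat this step, at the cost of two points for each dimension.
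\end{proof}

\section{Discussion}

We did not try to minimize the number of vertices. By \cite{khoury} and Theorem~\ref{thm:main}, the smallest $3$-polytope with vertices in general position and a disconnected flip graph has between $9$ and $2570$ vertices. Our examples persist under small perturbations, so they can be given integer coordinates. The proof uses several nested scales, however, and it would be good to have an example with small coordinates.

By \cite{dsu}, every triangulation in our locked components still has at least $n-4$ flips. These flips just never touch a sliver. Thus the large minimum degree that is special to convex position in dimension three does not imply connectivity.

The points $C$ of the scaffold have to be close to the facets they are placed on, since otherwise they do not see the inside of the twisted prisms. We do not know whether the construction can be moved onto a sphere. This case is interesting because polytopes inscribed in a sphere are the ideal polyhedra of hyperbolic space.

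\begin{question}
Is the flip graph of every finite set of points in general position on the $2$-sphere connected?
\end{question}

\end{document}
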